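# Elementary amenable groups are C\*-unique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\ell^1(G)$ has exactly one C\*-norm for every elementary amenable discrete group $G$, and in particular for every solvable group. The same holds for twisted crossed products with arbitrary C\*-algebra coefficients. This follows from two theorems on ideals. For every discrete group, a nonzero ideal of a reduced crossed product meets the crossed product by some amenable subgroup. If the amenable subgroups are elementary amenable, as in all linear groups, this subgroup can be taken finitely generated and virtually abelian. We also prove uniqueness for amenable micro-supported groups, and we answer a question of Austad and Thiel by giving groups without the ideal separation property.

## 1. Introduction

Groups are discrete. Ideals are closed and two-sided.

### 1.1. The problem and previous results

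Cabral, Forger and Melo [CFM] ask when a \*-algebra has a unique C\*-norm, and give criteria based on spectral invariance and smooth functional calculus. The classical test case is $\ell^1(G)$. A group $G$ is *C\*-unique* if $\ell^1(G)$ has only one C\*-norm. Such a group is amenable, and Leung and Ng [LN] asked whether every amenable discrete group is C\*-unique. For non-discrete groups the answer is no [B2].

Spectral invariance cannot go far here, because a finitely generated group with symmetric $\ell^1$-algebra is virtually nilpotent [Om].

The reduced form of the problem makes sense for all groups. One says that $G$ has the *ideal intersection property* if every nonzero ideal of $C^*_r(G)$ contains a nonzero element of $\ell^1(G)$. For amenable groups this is equivalent to C\*-uniqueness.

The best previous results known to me are the following; see also the introduction of [AT].

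- Groups of polynomial growth [BLSV] and semidirect products of abelian groups [B1] are C\*-unique. Flores [Fl] treats Fell bundles over groups of polynomial growth.
- Austad and Raum [AR] proved that locally virtually polycyclic groups are C\*-unique, and noted that their method covers metabelian groups.
- They also proved the ideal intersection property for acylindrically hyperbolic groups, lattices in connected Lie groups, and linear groups over the integers of a number field. Their general criterion allows commutative coefficients. It requires that the solvable subgroups of each finitely generated subgroup be polycyclic of bounded Hirsch length.

### 1.2. New results

A *$G$-graded C\*-algebra* is a C\*-algebra $B$ with closed subspaces $B_g$, $g\in G$, such that:

- $B_gB_h\subseteq B_{gh}$, $B_g^*=B_{g^{-1}}$, and $\sum_g B_g$ is dense;
- there is a faithful conditional expectation $E\colon B\to B_e$ that vanishes on $B_g$ for $g\ne e$.

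These are exactly the reduced C\*-algebras of Fell bundles, and the coefficient maps $B\to B_g$ are contractive [Ex, Ch. 19]. Examples are $C^*_r(G)$, twisted group algebras $C^*_r(G,\sigma)$, and all reduced twisted crossed products.

The sums $\sum b_g$ with $b_g\in B_g$ and $\sum\|b_g\|<\infty$ form a Banach \*-algebra $\ell^1(B)\subseteq B$. For a subgroup $H$, let $B_H$ be the closed span of the $B_h$ with $h\in H$. A family of subgroups *detects ideals* in $B$ if every nonzero ideal $J$ satisfies $J\cap B_H\neq0$ for some $H$ in the family.

**Theorem A.** *For every group $G$, the amenable subgroups detect ideals in every $G$-graded C\*-algebra. For $B=C^*_r(G,\sigma)$ a single subgroup suffices, namely the stabilizer of any point of the Furstenberg boundary of $G$.*

**Theorem B.** *Suppose that every finitely generated amenable subgroup of $G$ is elementary amenable. Then the finitely generated centre-by-finite subgroups detect ideals in every $G$-graded C\*-algebra.*

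Here *centre-by-finite* means that the centre has finite index. If $G$ is torsion-free, these subgroups are copies of $\mathbb Z^d$, by Schur's theorem. By the Tits alternative, Theorem B applies to every linear group over every field.

**Theorem C.**

1. *If $G$ is elementary amenable and $B$ is $G$-graded, then $\ell^1(B)$ has exactly one C\*-norm. In particular, $G$ is C\*-unique.*
2. *If $G$ is as in Theorem B and $B$ is $G$-graded, then every nonzero ideal of $B$ contains a nonzero element of $\ell^1(B)$.*
3. *A group has the ideal intersection property if its finitely generated amenable subgroups are C\*-unique. Hence all groups have this property if and only if all amenable groups are C\*-unique.*

A separate short argument covers the best-known non-elementary amenable groups. A group of homeomorphisms of a nonempty Hausdorff space is *micro-supported* if every nonempty open set supports a nontrivial element.

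**Theorem D.** *Every micro-supported group $G$ has the ideal intersection property. If $G$ is amenable and every nonempty open set supports a nontrivial element of finite order, then even $\mathbb CG$ has a unique C\*-norm.*

Thus the Basilica group, which is amenable [BV], is C\*-unique. The group ring of the Grigorchuk group [Gr] has a unique C\*-norm. So do the group rings of the finitely generated simple amenable groups of [Ma, JM]. For earlier examples of group rings with a unique C\*-norm, see [GMR, Sc].

Austad and Thiel asked whether distinct ideals of $C^*_r(G)$ always have distinct intersections with $\ell^1(G)$ [AT, Question E]. The answer is no.

**Theorem E.** *Let $\Gamma$ be a finitely generated non-exact group, and let $G=\mathbb Z\wr\Gamma$. Then $G$ has the ideal intersection property, but $C^*_r(G)$ has ideals $I\subsetneq J$ with $I\cap\ell^1(G)=J\cap\ell^1(G)$.*

We do not settle the Leung–Ng question for arbitrary amenable groups. Nor do we settle the stronger question of whether they are all \*-regular [AT, Question A].

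### 1.3. Method and credit

Compressing a graded algebra at a pure state of $B_e$ produces a projective representation of a subgroup, as in Mackey's analysis. This removes the coefficients.

Theorem A then follows from the boundary method of [BKKO], applied to a measure and a point simultaneously. Amenable stabilizers also appear in the intersection criteria of [KS] and in the description of maximal ideals in [BBLS].

Theorem B is an analytic counterpart of Zalesskii's intersection theorem for group rings of solvable groups [Pa, Ch. 9]. Its main step combines Kishimoto's numerical range argument [Ki] with averaging in the trace norm. For related uses of finite conjugacy classes, see [KKS].

Smooth functional calculus, in the form due to Dixmier [Di], enters only at the end, inside a virtually abelian subgroup.

## 2. Two standard facts

**(F1)** Let $J$ be an ideal of $B$, and let $C\subseteq B$ be a C\*-subalgebra with $J\cap C=0$. Then the quotient map is isometric on $C$, and every state of $C$ extends to a state of $B$ that vanishes on $J$.

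Consequently, if $G$ is a directed union of subgroups, these subgroups detect ideals in every $G$-graded algebra. Also, $J\cap B_H$ is an ideal of the $H$-graded algebra $B_H$, so detection results can be applied one after another.

**(F2)** If a state $\omega$ is multiplicative on a C\*-subalgebra $C$ containing the unit, then $\omega(cx)=\omega(c)\omega(x)=\omega(xc)$ for all $c\in C$ and all $x$.

## 3. Localization and the proof of Theorem A

Let $B$ be $G$-graded and put $A=B_e$. Fix an ideal $J$ of $B$ and a pure state $\psi$ of $A$.

Represent $B$ on the direct sum $\mathcal H$ of the GNS spaces of the states $\varphi\circ E$, where $\varphi$ runs over the states of $A$. This representation is faithful because $E$ is. We have $\mathcal H=\bigoplus_h\mathcal H_h$, where $\mathcal H_h$ is the closed span of the images of $B_h$, and $B_g\mathcal H_h\subseteq\mathcal H_{gh}$.

Let $f\in\ell^\infty(G)$ act on $\mathcal H_h$ as the scalar $f(h)$. With $(g\cdot f)(h)=f(g^{-1}h)$, we get

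$$bf=(g\cdot f)\,b\qquad(b\in B_g).\tag{1}$$

Let $R$ be the C\*-algebra generated by $B$ and $\ell^\infty(G)$. We work in $A^{**}\subseteq B^{**}\subseteq R^{**}$.

Let $p\in A^{**}$ be the support projection of $\psi$, so that $pap=\psi(a)p$ for $a\in A^{**}$. Let $z$ be the unit of $J^{**}$, which is a central projection of $B^{**}$. Put

$$W=pR^{**}p,\qquad \Sigma=\{\omega\text{ a state of }W:\ \omega(pz)=0\}.$$

The states in $\Sigma$ need not be normal, and $\Sigma$ is weak\* compact.

Let $\overline B_g$ be the weak\* closure of $B_g$, and put $V_g=p\overline B_gp\subseteq \overline B_g$. Then $V_gV_h\subseteq V_{gh}$, $V_g^*=V_{g^{-1}}$ and $V_e=\mathbb Cp$. So a nonzero element of $V_g$ is a multiple of a unitary $v_g$ of $W$. Every $y\in V_g$ then satisfies $y=v_g(v_g^*y)\in\mathbb Cv_g$. Hence

$$L=\{g\in G:V_g\ne0\}$$

is a subgroup. Taking $v_e=p$, we have $v_gv_h=\sigma(g,h)v_{gh}$ for a 2-cocycle $\sigma\colon L\times L\to\mathbb T$.

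Call $\omega\in\Sigma$ *regular on* a subgroup $H\le L$ if $\omega(v_h)=0$ for all $h\in H\setminus\{e\}$.

**Lemma 3.1.**

(a) *If $H\le L$ and $J\cap B_H=0$, then some $\omega\in\Sigma$ is regular on $H$.*

(b) *If some $\omega\in\Sigma$ is regular on $L$, then $\psi(E(J))=0$.*

*Proof.* (a) By (F1), the state $\psi\circ E$ of $B_H$ extends to a state of $B$ that vanishes on $J$. Extend it further to $R$, and regard it as a normal state $\varphi$ of $R^{**}$. Then $\varphi(p)=1$, $\varphi(z)=0$, and $\varphi$ vanishes on $\overline B_h$ for $h\in H\setminus\{e\}$. Take $\omega=\varphi|_W$.

(b) For $b\in B_g$ we have $pbp\in V_g$, and so $\omega(pbp)=\psi(E(b))$. By linearity and continuity this holds for all $b\in B$. If $b\in J$ is positive, then $0\le pbp\le\|b\|pz$, so $\psi(E(b))=0$. ∎

Since $E$ is faithful, $J=0$ as soon as the hypothesis of (b) holds for every pure state $\psi$.

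**Proof of Theorem A.** Suppose that $J\cap B_H=0$ for all amenable $H$. Fix $\psi$, and let $X$ be the Furstenberg boundary of $L$. We use three properties of this compact $L$-space [BKKO, §§2–3]:

- the orbit closure of every Radon probability measure contains a point mass;
- every point stabilizer $L_x$ is amenable;
- the fixed-point set of every element of $L$ is open.

Since $L$ acts freely on $G$ by left multiplication, there is an $L$-equivariant map $\beta\colon G\to X$. Relation (1) extends to $\overline B_g$. In particular, $p$ commutes with $\ell^\infty(G)$. So $\theta(f)=p\,(f\circ\beta)$ defines a unital \*-homomorphism $C(X)\to W$, and

$$v_g\theta(f)=\theta(g\cdot f)v_g\qquad(g\in L).\tag{2}$$

Fix any $x\in X$. By Lemma 3.1(a), some $\omega\in\Sigma$ is regular on $L_x$. Let $\mu=\omega\circ\theta$, a probability measure on $X$. Choose a net $(g_i)$ in $L$ and a point $y$ such that

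$$g_i\,\frac{\mu+\delta_x}{2}\longrightarrow\delta_y .$$

Then both $g_i\mu\to\delta_y$ and $g_ix\to y$.

The states $\omega_i=\omega(v_{g_i}^*\,\cdot\,v_{g_i})$ lie in $\Sigma$, because $z$ commutes with each $v_{g_i}$. Let $\omega'\in\Sigma$ be a cluster point. Since $\omega_i\circ\theta=g_i\mu$, we have $\omega'\circ\theta=\delta_y$.

Now let $g\in L\setminus\{e\}$. If $gy\ne y$, then (2) and (F2) give $\omega'(v_g)f(y)=f(g^{-1}y)\omega'(v_g)$ for all $f\in C(X)$. Thus $\omega'(v_g)=0$.

If $gy=y$, then $g$ fixes a neighbourhood of $y$, so it eventually fixes $g_ix$. Then $g_i^{-1}gg_i\in L_x\setminus\{e\}$, and hence $\omega_i(v_g)=0$. Again $\omega'(v_g)=0$.

So $\omega'$ is regular on $L$. As $\psi$ was arbitrary, $J=0$.

If $B$ is a twisted group algebra, then $A=\mathbb C$ and $L=G$. The proof used only that $J\cap B_{G_x}=0$ for one arbitrary point $x$. This gives the second assertion. ∎

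## 4. Twisted group algebras

Fix a group $G$ with a normalized 2-cocycle $\sigma$. Write $u_g$ for the canonical unitaries, and put $C(H)=C^*_r(H,\sigma)\subseteq C(G)$ for $H\le G$. Let $\tau$ be the canonical faithful trace, and let $E_H\colon C(G)\to C(H)$ be the $\tau$-preserving conditional expectation.

The completion of $C(G)$ in the norm $\|x\|_2=\tau(x^*x)^{1/2}$ is $\ell^2(G)$, with orthonormal basis $(u_g)$. The group $G$ acts unitarily on it by the conjugations $\operatorname{Ad}u_g$.

For a normal subgroup $N$, define the subgroup

$$\Delta(N)=\{g\in G:\ u_gu_n=u_nu_g\text{ for all }n\text{ in some finite-index subgroup of }N\}.$$

We use the following observation twice:

$$\text{every vector in }\ell^2(G)\text{ fixed by all }\operatorname{Ad}u_n,\ n\in N,\text{ is supported on }\Delta(N).\tag{3}$$

Indeed, the modulus of such a vector $\xi$ is constant on $N$-conjugacy classes. If $\xi(g)\ne0$, the centralizer $C_N(g)$ therefore has finite index in $N$. For $n\in C_N(g)$ we have $u_nu_gu_n^*=\lambda u_g$ with a scalar $\lambda$, and invariance of $\xi$ forces $\lambda=1$.

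### 4.1. Normal subgroups

For a C\*-algebra $D$, let $D^+_1$ denote its positive elements of norm one.

**Lemma 4.1.** *Let $A\subseteq B$ be C\*-algebras and let $D\subseteq A$ be a hereditary subalgebra. Let $\psi$ be a pure state of $A$ with $\|\psi|_D\|=1$ and support projection $p$. If $b\in B$ and $\|dbd\|\ge\delta$ for all $d\in D_1^+$, then $\|pbp\|\ge\delta$.*

*Proof.* The state $\psi|_D$ is pure and has the same support. By excision [AAP, Prop. 2.2], there is a decreasing net $(d_\lambda)$ in $D_1^+$ converging strongly to $p$.

Work in the universal representation of $B$. For $i=(\lambda,n)$ put $e_i=d_\lambda^n$, and choose unit vectors with $|\langle be_i\xi_i,e_i\eta_i\rangle|\ge\delta-1/n$. Let $\omega\in B^*$ be a cluster point of the functionals $\langle\,\cdot\,e_i\xi_i,e_i\eta_i\rangle$. Then $\|\omega\|\le1$ and $|\omega(b)|\ge\delta$.

For $\lambda\ge\mu$ we have

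$$\|(1-d_\mu)e_i\|^2\le\|e_i(1-d_\lambda)e_i\|\le 1/(2n).$$

Hence $\omega(d_\mu bd_\mu)=\omega(b)$ for every $\mu$. Taking the limit gives $\omega(pbp)=\omega(b)$. ∎

**Lemma 4.2.** *Let $N\trianglelefteq G$, $A=C(N)$, $g\notin N\Delta(N)$ and $b\in Au_g$. For every nonzero hereditary subalgebra $D\subseteq A$,*

$$\inf\{\|dbd\|:d\in D_1^+\}=0.$$

*Proof.* Suppose that the infimum is $\delta>0$. Write $b=au_g$ and $\alpha=\operatorname{Ad}u_g|_A$. Fix $d\in D_1^+$ and put $\eta=\delta\tau(d^2)>0$.

Let $\Phi$ be any finite convex combination of the maps $\operatorname{Ad}u_n$, $n\in N$. Set

$$y=\Phi(dbd)\in Au_g,\qquad h=\Phi(d^2)\in A.$$

We claim that the following inequality holds in $A$:

$$2\delta h\le\eta+\eta^{-1}yy^*.\tag{4}$$

It suffices to check this in each irreducible representation $\rho$ of $A$. If $\rho(D)=0$, then $\rho(h)=0$ and there is nothing to prove.

Otherwise let $\xi$ be a unit vector in $\mathcal K=\overline{\rho(D)\mathcal H_\rho}$, and let $p$ be the support of its vector state. Lemma 4.1 gives

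$$\delta\le\|pbp\|=\|pa\,\alpha(p)\|.$$

In particular, the minimal projections $p$ and $\alpha(p)$ lie in the same central summand $\mathcal B(\mathcal H_\rho)$ of $A^{**}$. So $\alpha$ preserves this summand, and we can fix a unitary $w$ with $\rho\circ\alpha=\operatorname{Ad}w\circ\rho$. The inequality now reads

$$|\langle\rho(a)w\xi,\xi\rangle|\ge\delta\quad\text{for all unit vectors }\xi\in\mathcal K.$$

By the Toeplitz–Hausdorff theorem, the numbers $\langle\rho(a)w\xi,\xi\rangle$ form a convex set. After multiplying $w$ by a scalar of modulus one, we may assume that they all have real part at least $\delta$.

Define $\tilde\rho(xu_g)=\rho(x)w$ for $x\in A$. This is an $A$-bimodule map, and $\operatorname{Re}\tilde\rho(dbd)\ge\delta\rho(d^2)$. Hence $Y=\tilde\rho(y)$ satisfies $\operatorname{Re}Y\ge\delta\rho(h)$ and $YY^*=\rho(yy^*)$. Since $2\operatorname{Re}Y\le\eta+\eta^{-1}YY^*$, this proves (4).

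Applying $\tau$ to (4) gives $\|y\|_2\ge\eta$. So the closed convex hull of the $N$-conjugates of $dbd$ in $\ell^2(G)$ does not contain $0$. Its unique element of least norm is nonzero, $N$-invariant and supported on $Ng$. This contradicts (3), because $Ng\cap\Delta(N)=\emptyset$. ∎

**Proposition 4.3.** *For every $N\trianglelefteq G$, the subgroup $M=N\Delta(N)$ detects ideals in $C(G)$.*

*Proof.* Let $J\ne0$ be an ideal, and choose a positive $x\in J$ with $\|E_N(x)\|=1$. Put $A=C(N)$. There are $b_j\in Au_{g_j}$ with $g_j\notin M$ such that

$$\Big\|x-E_M(x)-\sum_{j=1}^rb_j\Big\|\le\tfrac18.$$

We construct nonzero hereditary subalgebras $D_0\supseteq\dots\supseteq D_r$ of $A$. Let $D_0$ be the one generated by $(E_N(x)-\frac12)_+$. Then $dE_N(x)d\ge d^2/2$ for all positive $d\in D_0$.

Given $D_{j-1}$, use Lemma 4.2 to choose $d_j\in(D_{j-1})_1^+$ with $\|d_jb_jd_j\|\le1/(32r)$. Let $D_j$ be the hereditary subalgebra generated by $(d_j-\frac12)_+$. With $f(t)=1/\max(t,\frac12)$, each $d\in D_j$ satisfies $d=df(d_j)d_j$. Thus

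$$\|db_jd\|\le4\|d_jb_jd_j\|\le1/(8r)\qquad(d\in(D_j)_1^+).$$

Take $d\in(D_r)_1^+$. The element $c=dE_M(x)d\in C(M)$ satisfies

$$\|c\|\ge\|E_N(c)\|\ge\tfrac12,\qquad\|c-dxd\|\le\tfrac14.$$

Since $dxd\in J$, the quotient map is not isometric on $C(M)$. Hence $J\cap C(M)\ne0$. ∎

### 4.2. Finite and cyclic extensions

Call a subgroup $H\le G$ *good* if its finitely generated virtually abelian subgroups detect ideals in $C(H)$.

**Lemma 4.4.** *Let $A\subseteq B$ be a unital inclusion with a conditional expectation $E$ such that $x\le mE(x)$ for all $x\ge0$. If $I$ is an essential ideal of $B$ and $K$ is a nonzero ideal of $A$, then $I\cap K\ne0$.*

*Proof.* The set $\Lambda=\{a\in I:a\ge0,\ \|a\|<1\}$ is an increasing approximate unit of $I$. Let $\kappa\colon A\to M(K)$ be the canonical map to the multiplier algebra. Put

$$s=\sup_{a\in\Lambda}\|\kappa(E(a))\|,\qquad \varepsilon=1/(2m).$$

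Choose $a\in\Lambda$ with $\|\kappa(E(a))\|>s-\varepsilon$. Then $h=(E(a)-s+\varepsilon)_+$ satisfies $hK\ne0$. Choose $k\in hK$ of norm one.

We have $k^*E(a)k\ge(s-\varepsilon)k^*k$, while $k^*E(a')k\le s\,k^*k$ for every $a'\in\Lambda$. So for $a'\ge a$,

$$0\le k^*(a'-a)k\le m\,k^*E(a'-a)k\le\tfrac12.$$

Since $I$ is essential, $B$ embeds in $M(I)$, where $a'\to1$ strictly. Therefore $\|k^*k-k^*ak\|\le\frac12$. The norm-one element $k^*k\in K$ thus has distance at most $\frac12$ from $I$, and $I\cap K\ne0$ by (F1). ∎

**Proposition 4.5.** *If $G$ has a good subgroup $N$ of finite index, then $G$ is good.*

*Proof.* Put $B=C(G)$, $A=C(N)$ and $m=[G:N]$. On $\ell^2(G)$ we have $E_N(x)=\sum_{i=1}^mP_ixP_i$, where the $P_i$ are the projections onto the cosets $Ng$. Hence $x\le mE_N(x)$ for $x\ge0$.

For $x\in B$, let $T(x)$ be the orthogonal projection of $x$ onto the conjugation-invariant vectors in $\ell^2(G)$. It lies in the $\|\cdot\|_2$-closed convex hull of the conjugates $u_gxu_g^*$. So it is a weak operator limit of convex combinations of these conjugates. Thus $T(x)$ is central in $B''$, with $\|T(x)\|\le\|x\|$ and $\tau(T(x))=\tau(x)$.

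Let $F$ be the normal subgroup of elements of $G$ with finite conjugacy class. The vector $T(u_g)$ is supported on the class of $g$, and by (3) it vanishes unless $g\in F$. By continuity, $T(B)\subseteq C(F)$.

Let $J\ne0$ be an ideal of $B$, with annihilator $J^\perp$. Choose a nonzero positive $x\in J$ and put $c=T(x)\in C(F)$. This element is positive, nonzero and central. It lies in the weak closure of $J$, so $cJ^\perp=0$. The essential ideal $I=J+J^\perp$ therefore satisfies $cI\subseteq J$.

The element $w=E_N(c^2)$ is nonzero, positive and central in $A$. Put $K=\overline{wA}$. By Lemma 4.4, $I\cap K$ is a nonzero ideal of $A$. As $N$ is good, there are a finitely generated virtually abelian $H\le N$ and a nonzero $a\in I\cap K\cap C(H)$.

Since $0\neq a\in\overline{wA}$, we have $E_N((ca)^*ca)=a^*wa\ne0$. Hence

$$0\ne ca\in J\cap C(HF).$$

Finally, $HF$ is the directed union of the groups $HD$, where $D$ is generated by finitely many finite conjugacy classes. The centralizer $C_G(D)$ has finite index in $G$, so the centre $Z(D)$ has finite index in $D$. Let $H_0$ be an abelian subgroup of finite index in $H\cap C_G(D)$. Then $H_0Z(D)$ is abelian and has finite index in $HD$.

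So each $HD$ is finitely generated and virtually abelian, and (F1) completes the proof. ∎

**Proposition 4.6.** *Suppose that $N\trianglelefteq G$, that $G/N\cong\mathbb Z$, and that all finite-index subgroups of $N$ are good. Then $G$ is good.*

*Proof.* By Proposition 4.3, it suffices to show that $M=N\Delta(N)$ is good. This is clear if $M=N$.

Otherwise $M/N$ is infinite cyclic, generated by the image of some $t\in\Delta(N)$. Choose a finite-index subgroup $N_0\le N$ such that $u_t$ commutes with $C(N_0)$. Then $P=N_0\times\langle t\rangle$ has finite index in $M$. By Proposition 4.5, it suffices to show that $P$ is good.

The elements $u_nu_t^k$ form an orthonormal basis of $\ell^2(P)$, so

$$C(P)\cong C(\mathbb T)\otimes C(N_0).$$

Here $C(\mathbb T)$ is the algebra of continuous functions on the circle, generated by $u_t$.

Let $J\ne0$ be an ideal of $C(P)$. Choose a positive $x\in J$ and $\zeta_0\in\mathbb T$ with $\|x(\zeta_0)\|=1$. Let $f\ne0$ be a continuous function supported where $\|x(\zeta)-x(\zeta_0)\|<\frac12$, and put $a_0=(x(\zeta_0)-\frac12)_+\ne0$.

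Every irreducible representation of $C(P)$ has the form $\rho\circ\mathrm{ev}_\zeta$. If it kills $J$ and $f(\zeta)\ne0$, then $\|\rho(x(\zeta_0))\|\le\frac12$, so $\rho(a_0)=0$. It follows that $f\otimes a_0\in J$.

Thus $\{a\in C(N_0):f\otimes a\in J\}$ is a nonzero ideal. It contains a nonzero $a\in C(H)$ for some finitely generated virtually abelian $H\le N_0$. Then $0\ne f\otimes a\in J\cap C(H\times\langle t\rangle)$. ∎

### 4.3. The induction

**Theorem 4.7.** *If $G$ is elementary amenable and $\sigma$ is any 2-cocycle, then the finitely generated centre-by-finite subgroups detect ideals in $C^*_r(G,\sigma)$.*

*Proof.* Let $\mathcal D$ be the class of groups in which every subgroup is good for every 2-cocycle on that subgroup. By (F1), $\mathcal D$ is closed under directed unions.

Let $\mathcal Q$ be the class of groups $Q$ such that $N\in\mathcal D$ and $G/N\cong Q$ together imply $G\in\mathcal D$. This class is closed under extensions and directed unions.

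It contains all finite groups and $\mathbb Z$. To see this, apply Proposition 4.5 or 4.6 to each subgroup $G_1\le G$ and its normal subgroup $G_1\cap N$. Hence $\mathcal Q$ contains all abelian groups.

The elementary amenable groups form the smallest class that contains the finite and the abelian groups and is closed under extensions and directed unions [Ch, §2]. So they all lie in $\mathcal Q$. Taking $N=\{e\}$ shows that they lie in $\mathcal D$.

It remains to pass from virtually abelian to centre-by-finite subgroups. Let $H$ be finitely generated, with an abelian normal subgroup $N$ of finite index. By Proposition 4.3 applied to $H$, the subgroup $M=N\Delta(N)$ detects ideals in $C(H)$.

The group $M$ has finite index in $H$, so it is finitely generated. It is generated by $N$ and finitely many elements of $\Delta(N)$. Hence some finite-index subgroup of $N$ is central in $M$. ∎

## 5. Proofs of Theorems B and C

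**Proof of Theorem B.** By Theorem A and (F1), we may assume that $G$ is finitely generated and amenable, hence elementary amenable. Suppose that $J\cap B_H=0$ for all finitely generated centre-by-finite subgroups $H$.

Fix a pure state $\psi$ of $B_e$, and use the notation of Section 3. By Lemma 3.1(a), $\Sigma$ is nonempty, so the projection $q=(1-z)p$ is nonzero.

The map $g\mapsto qv_g$ is a $\sigma$-representation of $L$ in $qWq$. Since $L$ is amenable, it extends to a unital \*-homomorphism

$$\pi\colon C^*_r(L,\sigma)\to qWq.$$

Let $H\le L$ be finitely generated and centre-by-finite. By Lemma 3.1(a), some $\omega\in\Sigma$ is regular on $H$. Then $\omega\circ\pi=\tau$ on $C^*_r(H,\sigma)$. Since $\tau$ is faithful, $\pi$ is injective on this subalgebra. By Theorem 4.7, $\pi$ is injective.

Therefore $\tau\circ\pi^{-1}$ extends to a state of $W$ that takes the value $1$ at $q$. This state belongs to $\Sigma$ and is regular on $L$. Lemma 3.1(b) gives $\psi(E(J))=0$. Since $\psi$ was arbitrary, $J=0$. ∎

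The last ingredient is known [Di, Fl]. We include its proof.

**Lemma 5.1.** *Let $H$ be finitely generated and virtually abelian, and let $B$ be $H$-graded. Every nonzero ideal $J$ of $B$ contains a nonzero element of $\ell^1(B)$.*

*Proof.* Choose a positive $x\in J$ of norm one. Choose a self-adjoint finite sum $b=\sum_{g\in S}b_g$ with $e\in S$ and $\|x-b\|<\frac14$. The image of $b$ in $B/J$ has norm less than $\frac14$, while the spectrum of $b$ meets $[\frac34,\frac54]$.

Take $f\in C_c^\infty((\frac12,2))$ equal to $1$ on $[\frac34,\frac54]$. Then $0\ne f(b)\in J$.

The function $t\mapsto \exp(itb)-1$ is continuous into $\ell^1(B)$. Each coefficient of $\exp(itb)-1$ has norm at most $2$. Put $n=\lceil6|t|\,\|b\|_1\rceil$. Only terms of degree $k>n$ in the exponential series contribute to coefficients outside $S^n$. Hence

$$\|\exp(itb)-1\|_1\le2|S^n|+\sum_{k>n}\frac{(|t|\,\|b\|_1)^k}{k!}\le2|S^n|+1.$$

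The right side grows at most polynomially in $|t|$.

Write $f(s)=\int\hat f(t)\exp(its)\,dt$, where $\hat f$ is a Schwartz function. Since $f(0)=0$,

$$f(b)=\int\hat f(t)\,(\exp(itb)-1)\,dt,$$

and this integral converges in $\ell^1(B)$. ∎

**Proof of Theorem C.** Part 2 follows from Theorem B and Lemma 5.1.

For part 1, let $\nu$ be a C\*-norm on $\ell^1(B)$. Then $\nu\le\|\cdot\|_1$, as for any Banach \*-algebra with isometric involution. Since $G$ is amenable, the full and reduced C\*-algebras of the Fell bundle coincide [Ex, Ch. 20]. So $\nu\le\|\cdot\|_B$ on finite sums, and hence on $\ell^1(B)$.

The identity map therefore extends to a \*-homomorphism from $B$ to the $\nu$-completion. Its kernel meets $\ell^1(B)$ trivially, so the kernel is zero by part 2. The homomorphism is then isometric, and $\nu=\|\cdot\|_B$.

For part 3, Theorem A and (F1) show that a nonzero ideal of $C^*_r(G)$ meets $C^*_r(H)$ for some finitely generated amenable $H$. If $H$ is C\*-unique, this intersection contains a nonzero element of $\ell^1(H)$. The last assertion follows because the two properties agree for amenable groups. ∎

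## 6. Proofs of Theorems D and E

**Proof of Theorem D.** Let $G$ be micro-supported on $X$. An isolated point would support no nontrivial element, so all nonempty open subsets of $X$ are infinite.

Let $S\subseteq G\setminus\{e\}$ be finite. Each $s\in S$ moves a nonempty open set of points. So we can choose points $x_s$ such that the points $x_s$ and $sx_s$, for $s\in S$, are all distinct. Choose open neighbourhoods $U_s$ of $x_s$ such that the sets $U_s$ and $sU_s$ are all pairwise disjoint.

Take $g_s\ne e$ supported in $U_s$, and put $h_s=sg_ss^{-1}$. The elements $g_s,h_s$ generate the direct product $H_S$ of their cyclic groups. Hence $H_S$ has a character $\chi$ with $\chi(g_s)=1\ne\chi(h_s)$ for all $s\in S$.

Suppose that an ideal $J$ of $C^*_r(G)$ meets every $C^*_r(H_S)$ trivially. By (F1), $\chi$ extends to a state $\varphi_S$ that vanishes on $J$. By (F2),

$$\chi(h_s)\varphi_S(u_s)=\varphi_S(u_{h_s}u_s)=\varphi_S(u_su_{g_s})=\varphi_S(u_s).$$

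So $\varphi_S(u_s)=0$ for $s\in S$. As $S$ increases, $\varphi_S$ converges weak\* to $\tau$. Thus $\tau(J)=0$, and $J=0$.

The finitely generated abelian groups $H_S$ therefore detect ideals. Lemma 5.1 gives the first assertion.

Under the additional hypotheses, we can choose all $H_S$ finite. Then every nonzero ideal of $C^*(G)=C^*_r(G)$ meets $\mathbb CG$. Every C\*-norm on $\mathbb CG$ comes from a quotient of $C^*(G)$, so there is only one. ∎

**Proof of Theorem E.** Finitely generated non-exact groups exist [Os]. Write $G=N\rtimes\Gamma$ with $N=\bigoplus_\Gamma\mathbb Z$. No nontrivial element of $\Gamma$ fixes a finite-index subgroup of $N$ pointwise, so $\Delta(N)=N$. Proposition 4.3, (F1) and Lemma 5.1 now give the ideal intersection property.

Consider $\ell^\infty(\Gamma)\rtimes_r\Gamma$. It contains the ideal $\mathcal K=c_0(\Gamma)\rtimes_r\Gamma$. It also contains the ideal $\mathcal G\supseteq\mathcal K$ of *ghosts*, the elements whose coefficients all lie in $c_0(\Gamma)$. Since $\Gamma$ is not exact, it does not have property A [Oz]. By the theorem of Roe and Willett [RW], there is an element $T\in\mathcal G\setminus\mathcal K$.

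Projections span a dense subspace of $\ell^\infty(\Gamma)$. So $T$ lies in the C\*-algebra generated by $\Gamma$ and countably many projections $p_1,p_2,\ldots\in\ell^\infty(\Gamma)$. The C\*-algebra generated by the unitary

$$v=\exp\Big(i\sum_{n\ge1}3^{-n}p_n\Big)$$

contains every $p_n$.

Sending the standard generators of $N$ to the translates of $v$ gives an equivariant \*-homomorphism $C^*(N)\to\ell^\infty(\Gamma)$. It induces a \*-homomorphism

$$\pi\colon C^*_r(G)=C^*(N)\rtimes_r\Gamma\longrightarrow\ell^\infty(\Gamma)\rtimes_r\Gamma$$

whose image contains $T$. Thus $I=\pi^{-1}(\mathcal K)$ is strictly contained in $J=\pi^{-1}(\mathcal G)$.

If $f\in J\cap\ell^1(G)$, then $\pi(f)$ is an absolutely convergent sum $\sum_\gamma a_\gamma u_\gamma$ with every $a_\gamma\in c_0(\Gamma)$. Hence $\pi(f)\in\mathcal K$, and $f\in I$. ∎

## References

[AAP] C. Akemann, J. Anderson, G. Pedersen, Excising states of C\*-algebras, Canad. J. Math. 38 (1986).

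[AR] A. Austad, S. Raum, Detecting ideals in reduced crossed product C\*-algebras of topological dynamical systems, arXiv:2301.01027.

[AT] A. Austad, H. Thiel, The ideal separation property for reduced group C\*-algebras, arXiv:2408.14880.

[B1] J. Boidol, \*-regularity of some classes of solvable groups, Math. Ann. 261 (1982).

[B2] J. Boidol, Group algebras with a unique C\*-norm, J. Funct. Anal. 56 (1984).

[BBLS] K. A. Brix, C. Bruce, K. Li, E. Scarparo, Maximal ideals of reduced group C\*-algebras and Thompson's groups, arXiv:2403.13645.

[BKKO] E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, C\*-simplicity and the unique trace property for discrete groups, Publ. Math. IHÉS 126 (2017).

[BLSV] J. Boidol, H. Leptin, J. Schürman, D. Vahle, Räume primitiver Ideale von Gruppenalgebren, Math. Ann. 236 (1978).

[BV] L. Bartholdi, B. Virág, Amenability via random walks, Duke Math. J. 130 (2005).

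[CFM] R. Cabral, M. Forger, S. Melo, Differential norms and Rieffel algebras, arXiv:2110.02380.

[Ch] C. Chou, Elementary amenable groups, Illinois J. Math. 24 (1980).

[Di] J. Dixmier, Opérateurs de rang fini dans les représentations unitaires, Publ. Math. IHÉS 6 (1960).

[Ex] R. Exel, Partial Dynamical Systems, Fell Bundles and Applications, Amer. Math. Soc., 2017.

[Fl] F. Flores, Polynomial growth and functional calculus in algebras of integrable cross-sections, arXiv preprint, 2024.

[GMR] R. Grigorchuk, M. Musat, M. Rørdam, Just-infinite C\*-algebras, arXiv:1604.08774.

[Gr] R. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

[JM] K. Juschenko, N. Monod, Cantor systems, piecewise translations and simple amenable groups, Ann. of Math. 178 (2013).

[Ki] A. Kishimoto, Outer automorphisms and reduced crossed products of simple C\*-algebras, Comm. Math. Phys. 81 (1981).

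[KKS] M. Kennedy, L. Kroell, C. Sehnem, Primality and the ideal intersection property for reduced crossed products, arXiv:2504.14454.

[KS] M. Kennedy, C. Schafhauser, Noncommutative boundaries and the ideal structure of reduced crossed products, Duke Math. J. 168 (2019).

[LN] C.-W. Leung, C.-K. Ng, Some permanence properties of C\*-unique groups, J. Funct. Anal. 210 (2004).

[Ma] H. Matui, Some remarks on topological full groups of Cantor minimal systems, Internat. J. Math. 17 (2006).

[Om] T. Omland, Discrete hermitian groups are FC-hypercentral, arXiv:2610.40226.

[Os] D. Osajda, Small cancellation labellings of some infinite graphs and applications, Acta Math. 225 (2020).

[Oz] N. Ozawa, Amenable actions and exactness for discrete groups, C. R. Acad. Sci. Paris 330 (2000).

[Pa] D. Passman, The Algebraic Structure of Group Rings, Wiley, 1977.

[RW] J. Roe, R. Willett, Ghostbusting and property A, J. Funct. Anal. 266 (2014).

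[Sc] E. Scarparo, A torsion-free algebraically C\*-unique group, arXiv:2003.04765.
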